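\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qu}[thm]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\Zar}{\mathrm{Zar}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}

\begin{document}
\title{Zariski and Nisnevich $K$-cohomology of regular local rings of mixed characteristic}
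\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a regular noetherian scheme of finite dimension and $\cK_n$ the sheaf of Quillen $K$-groups of degree $n$. Gersten's conjecture predicts that $\cK_n$ has the same cohomology in the Zariski and Nisnevich topologies, and this is a theorem when $X$ is a scheme over a field. We disprove the prediction in mixed characteristic and find its exact range of validity with rational coefficients: for each $i\geq 0$, the map $H^i_{\Zar}(X,\cK_n)_{\Q}\to H^i_{\Nis}(X,\cK_n)_{\Q}$ is bijective for all such $X$ if and only if $n\leq 2$. The counterexamples are explicit local rings of hypersurfaces over $\Z$, in any odd residue characteristic. In particular, for every $n\geq 3$ we obtain a regular local ring $R$ and an element of infinite order in $K_n(R)$ which vanishes on the henselization of $R$.
\end{abstract}

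\section{Introduction}

Let $X$ be a regular noetherian scheme of finite dimension. For $t\in\{\Zar,\Nis\}$, write $\cK_n$ for the $t$-sheaf associated with $U\mapsto K_n(U)$. Each of the two topologies has a descent spectral sequence
\begin{equation*}
E_2^{i,-n}=H^i_t(X,\cK_n)\Rightarrow K_{n-i}(X)
\end{equation*}
(cf.\ \cite{BG}, \cite{Ni}), and the change of topology gives homomorphisms
\begin{equation}\label{comp}
H^i_{\Zar}(X,\cK_n)\longrightarrow H^i_{\Nis}(X,\cK_n).
\end{equation}
By the \textbf{comparison problem} we mean the question whether (\ref{comp}) is always bijective.

The answer is affirmative for $X$ if the Gersten complex
\begin{equation}\label{ger}
0\to K_n(A)\to \bigoplus_{x\in \Spec(A)^{(0)}}K_n(\kappa(x))\to\bigoplus_{x\in \Spec(A)^{(1)}}K_{n-1}(\kappa(x))\to\cdots
\end{equation}
is exact for all local rings $A$ of all \'etale $X$-schemes (cf.\ \S\ref{low}). Thus the bijectivity of (\ref{comp}) is one of the predictions of Gersten's conjecture (\cite[\S7, Conjecture 5.10]{Q2}), and it holds for schemes over a field by Quillen (\cite[\S7, Theorem 5.11]{Q2}) and Panin (\cite[Theorem A]{Pa}). Its analogue with finite coefficients holds for unramified regular schemes, by the work of Gillet and Levine (\cite{GL}) and Skalit (\cite[Corollary 5.7]{Sk}).

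Gersten's conjecture was recently disproved for ramified regular local rings, by Feld with coefficients $\Z/3$ (\cite{Fe}) and in two preprints of OpenAI with integral coefficients (\cite{O5}, \cite{O3}). These papers construct classes which vanish on the fraction field. That does not decide the comparison problem, since such a class may survive on the henselization and contribute equally to both sides of (\ref{comp}). Feld's ring, for instance, is complete, so the comparison map for its spectrum is bijective. To our knowledge, no regular scheme was known for which (\ref{comp}) is not bijective.

We answer the comparison problem in the negative, and solve it in every bidegree with rational coefficients.

\begin{thm}[cf.\ Proposition \ref{small} and \S\ref{end}]\label{main}
Let $i\geq 0$ and $n\geq 0$ be integers. The homomorphism
\begin{equation*}
H^i_{\Zar}(X,\cK_n)_{\Q}\longrightarrow H^i_{\Nis}(X,\cK_n)_{\Q}
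\end{equation*}
is bijective for every regular noetherian scheme $X$ of finite dimension if and only if $n\leq 2$.
\end{thm}

The case $n\leq 2$ is a consequence of the work of Soul\'e (\cite{So}). What is new is the failure for all $n\geq 3$ and all $i$. If $X$ is the spectrum of a local ring $R$, the source of (\ref{comp}) is zero for $i>0$ and equals $K_n(R)$ for $i=0$. So this failure is contained in the next two theorems.

\begin{thm}[cf.\ Theorem \ref{A} and Theorem \ref{C}]\label{higher}
Let $p$ be an odd prime, $n\geq 3$ and $i\geq 1$. There is a regular local ring $R$, essentially of finite type over $\Z_{(p)}$, such that
\begin{equation*}
H^i_{\Nis}(\Spec(R),\cK_n)_{\Q}\neq 0 .
\end{equation*}
One can take $\dim R=i+1$ if $n$ is even and $\dim R=i+3$ if $n$ is odd.
\end{thm}

\begin{thm}[cf.\ Theorem \ref{B} and Theorem \ref{C}]\label{hens}
Let $p$ be an odd prime and $n\geq 3$. There are a regular local ring $R$, essentially of finite type over $\Z_{(p)}$, and an element of infinite order in $K_n(R)$ whose image in $H^0_{\Nis}(\Spec(R),\cK_n)$ is zero. This element vanishes on the henselization and on the completion of $R$. One can take $R$ of dimension $4$ with residue field $\F_p$. If $n$ is odd, there is also an example of dimension $2$.
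\end{thm}

Let us sketch the argument. On singular schemes the two topologies differ already for the sheaves $\Z$ and $\mathbb{G}_m$, because henselization changes irreducible components and class groups (cf.\ \cite[\S1]{Gr} for the \'etale topology). A regular scheme $X$ over $\Z_{(p)}$ can become singular over the integers of a quadratic field $E$ ramified at $p$. In \S\ref{rel} we multiply by a Borel class of $E$ to obtain homomorphisms
\begin{equation*}
\tau\colon K_q(V\otimes E)\to K_{q+2j-1}(V)\qquad (j\geq 2),
\end{equation*}
natural in the \'etale $X$-scheme $V$. They carry the discrepancy from the singular base change to $X$ itself, where Beilinson's regulator detects it. In \S\ref{nc} we arrange that the sheaf associated with $V\mapsto \Pic(V\otimes E)$ contains a twisted constant sheaf on a normal crossing variety with $r$ components, which has cohomology in degree $r-1$. In \S\ref{kernel} we construct a line bundle of infinite order on $X\otimes E$ which is trivial Nisnevich locally on $X$.

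The closest earlier construction is that of Feld (\cite{Fe}). He transfers a Bott element of a ramified quadratic extension from a divisor, and detects the result after base change as a product with the class of a line bundle. We use the same device with a Borel class in place of the Bott element.

\subsection*{Notations}
For an abelian group $M$, put $M_{\Q}=M\otimes\Q$. The set of points of codimension $a$ of a scheme $X$ is written $X^{(a)}$, and $\kappa(x)$ is the residue field at $x$. For a $\Z_{(p)}$-scheme $V$ and a $\Z_{(p)}$-algebra $\Lambda$, put $V_\Lambda=V\otimes_{\Z_{(p)}}\Lambda$. The $K$-theory spectra of vector bundles and of coherent sheaves are $K$ and $G$. We put $\R(e)=(2\pi\sqrt{-1})^e\R$.

From \S\ref{rel} on, we fix an odd prime $p$ and an integer $j\geq 2$, and put
\begin{equation*}
\varepsilon=(-1)^{j-1},\qquad s=\sqrt{\varepsilon p}\in\C,\qquad O=\Z_{(p)}[s],\qquad E=\Q(s)\subset\Qb\subset\C .
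\end{equation*}
The action of the conjugation $s\mapsto -s$ is denoted by a bar. We fix a valuation ring $\Omega$ of $\Qb$ with residue field $\overline{\F}_p$. Finally, $B=\Z[c]_{(p)}$, where $c$ is a variable. This is a discrete valuation ring with residue field $k=\F_p(c)$.

\section{The comparison in degrees at most two}\label{low}

\begin{lem}\label{acyc}
Let $X$ be a noetherian scheme. For each $x\in X$, let $M_x$ be a presheaf of abelian groups on finite \'etale $\kappa(x)$-schemes which takes finite disjoint unions to products. Then
\begin{equation*}
V\mapsto \bigoplus_{x\in X} M_x(V\times_X\Spec\kappa(x))
\end{equation*}
is a sheaf on \'etale $X$-schemes of finite type for the Zariski and Nisnevich topologies. It has no higher cohomology in either of them.
\end{lem}

\begin{proof}
Every covering of a finite \'etale $\kappa(x)$-scheme has a section. Hence $M_x$ is a sheaf whose higher cohomology and higher direct images on $X$ vanish. Cohomology on $X$ commutes with direct sums.
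\end{proof}

\begin{prop}[cf.\ \cite{So}]\label{small}
If $n\leq 2$, then (\ref{comp}) is bijective after tensoring with $\Q$.
\end{prop}

\begin{proof}
It is enough to prove that (\ref{ger}) is rationally exact for every regular local ring $A$. In that case the Gersten complexes of the \'etale $X$-schemes resolve $\cK_n\otimes\Q$ in both topologies. The two resolutions are acyclic by Lemma \ref{acyc}, and they have the same global sections.

For $n\leq 1$ the exactness holds because $A$ is factorial. For $n=2$ we use two results of Soul\'e (\cite[\S2 and Th\'eor\`eme 4]{So}). First, for a local ring, $K_q\otimes\Q$ is of pure Adams weight $q$ if $q\leq 2$, and has weights between $2$ and $q$ if $q\geq2$. Second, the Adams operations act on the coniveau spectral sequence
\begin{equation*}
E_1^{a,-b}=\bigoplus_{x\in\Spec(A)^{(a)}}K_{b-a}(\kappa(x))_{\Q}\Rightarrow K_{b-a}(A)_{\Q},
\end{equation*}
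with the weights of $K_{b-a}(\kappa(x))_{\Q}$ shifted up by $a$. Hence the weight $2$ part of $E_1$ consists of the whole row $b=2$ and of terms with $a=0$, $b>2$. No differential $d_r$ with $r\geq2$ joins two of these terms. So $E_2^{a,-2}$ is the weight $2$ part of $K_{2-a}(A)_{\Q}$, which is $K_2(A)_{\Q}$ for $a=0$ and zero for $a>0$.
\end{proof}

\section{A relation between $K$-cohomology and Picard groups}\label{rel}

In the rest of the paper, $X=\Spec(R)$, where $R$ is a regular local ring which is flat and essentially of finite type over $\Z_{(p)}$. Presheaves are defined on the affine \'etale $X$-schemes $V$. Sheaves and cohomology on $X$ refer to the Nisnevich topology.

A \emph{model} of $V$ is a regular affine scheme $W$ of finite type over $\Z_{(p)}$ of which $V$ is a localization. Its generic fiber is smooth over $\Q$. We define
\begin{equation*}
H^m_{\mathrm B}(V,\R(e))=\varinjlim_W H^m(W(\C),\R(e)),
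\end{equation*}
and likewise with other coefficients, and for the scheme $\eta_V$ of generic points of $V$. These groups are functorial in $V$. Through the inclusion $\Qb\subset\C$, a unit $u$ and a line bundle $L$ on $V_E$ or on $V_{\Qb}$ have classes $\cl(u)\in H^1_{\mathrm B}(V,\R(1))$ and $c_1(L)\in H^2_{\mathrm B}(V,\R(1))$.

\subsection{Multiplication by a Borel class}

For a smooth complex variety $T$, Beilinson's Chern character
\begin{equation*}
\ch_e\colon K_q(T)\to H^{2e-q}_{\mathcal D}(T,\R(e))
\end{equation*}
is natural and multiplicative (\cite[\S2]{Be}, \cite{Gi}). Write $\ch_e^{\mathrm B}$ for its composite with the map to $H^{2e-q}(T,\R(e))$. For $T=\Spec(\C)$ and $q=2j-1$, the target is $\C/\R(j)$ if $e=j$ and is zero otherwise.

\begin{lem}\label{borel}
There is an element $\alpha\in K_{2j-1}(O)$ such that $\bar\alpha=-\alpha$, the image of $\alpha$ in $K_{2j-1}(\F_p)$ is zero, and $\ch_j(\alpha)\neq0$ in $\C/\R(j)$.
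\end{lem}

\begin{proof}
The field $E$ is imaginary for even $j$ and real for odd $j$. By Borel's theorem (\cite{Bo}), the rank of $K_{2j-1}(E)$ exceeds that of $K_{2j-1}(\Q)$ by one. The map $K_{2j-1}(O)\to K_{2j-1}(E)$ is surjective, since $K_{2j-2}(\F_p)=0$ (\cite{Q1}). So there is $\alpha_0\in K_{2j-1}(O)$ such that $\alpha=\alpha_0-\bar\alpha_0$ has infinite order in $K_{2j-1}(E)$. It reduces to zero because conjugation acts trivially on the residue field.

By Borel's theorem and the comparison of the two regulators (\cite{Bu}), the maps $\ch_j$ at the two complex embeddings of $E$ are jointly injective modulo torsion. Their values on $\alpha$ are opposite, so both are nonzero.
\end{proof}

We fix such an $\alpha$, and write $K^E$ for the presheaf of spectra $V\mapsto K(V_E)$.

\begin{lem}\label{tau}
There is a morphism of presheaves of spectra $\tau\colon\Sigma^{2j-1}K^E\to K$ such that
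\begin{equation}\label{res}
\tau(\beta)|_{V_E}=\alpha\cdot(\beta-\bar\beta)\qquad\text{for all }\beta\in K_q(V_E).
\end{equation}
\end{lem}

\begin{proof}
Localization (\cite[\S7, Proposition 3.2]{Q2}) gives a cofiber sequence of presheaves of spectra
\begin{equation*}
G(V_{\F_p})\to G(V_O)\to G(V_E)=K(V_E).
\end{equation*}
The tensor product over $O$ gives a pairing $K(O)\wedge G(V_O)\to G(V_O)$, natural in $V$. Its restriction to $K(O)\wedge G(V_{\F_p})$ factors through $K(\F_p)\wedge G(V_{\F_p})$, again naturally in $V$. By Lemma \ref{borel}, multiplication by $\alpha$ is therefore null on the presheaf $\Sigma^{2j-1}G(V_{\F_p})$. So it factors as
\begin{equation*}
\Sigma^{2j-1}G(V_O)\to\Sigma^{2j-1}K(V_E)\xrightarrow{\ \alpha'\ }G(V_O).
\end{equation*}
Let $\tau$ be $\alpha'$ followed by the transfer $G(V_O)\to G(V)=K(V)$.

On the object $V_{\Q}=V[1/p]$ of the site, the first arrow above is the identity, so $\alpha'$ is multiplication by $\alpha$. By naturality, $\tau(\beta)|_{V_{\Q}}$ is the transfer of $\alpha\beta$ along the Galois covering $V_E\to V_{\Q}$. Its pull-back to $V_E$ is $\alpha\beta+\bar\alpha\bar\beta=\alpha(\beta-\bar\beta)$.
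\end{proof}

\begin{lem}\label{reg}
\begin{enumerate}
\item There is a natural homomorphism $\rho\colon K_{2j}(V)\to H^1_{\mathrm B}(V,\R(1))$ such that $\rho\tau(\beta)=\cl(\det\beta/\overline{\det\beta})$ for $\beta\in K_1(V_E)$.
\item Let $\beta\in K_q(X_E)$. If $\tau(\beta)$ is torsion, then $\ch^{\mathrm B}_{q+1}(\beta-\bar\beta)=0$ in $H^{q+2}_{\mathrm B}(X,\R(q+1))$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T$ be a smooth complex variety. By \cite[\S\S2--3]{EV} there is an exact sequence
\begin{equation*}
F^{e+j}H^m(T,\C)\to H^m(T,\C/\R(e+j))\xrightarrow{\partial}H^{m+1}_{\mathcal D}(T,\R(e+j))\to F^{e+j}H^{m+1}(T,\C),
\end{equation*}
and the product of $a\in\C/\R(j)$ with $y\in H^m_{\mathcal D}(T,\R(e))$ is $\pm\partial(a\cdot y_{\mathrm B})$, where $y_{\mathrm B}\in H^m(T,\R(e))$ is the Betti class of $y$. For $\beta'\in K_q(T)$ and $m=2e-q$ we get
\begin{equation}\label{prod}
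\ch_{e+j}(\alpha\beta')=\pm\partial\bigl(\ch_j(\alpha)\cdot\ch_e^{\mathrm B}(\beta')\bigr).
\end{equation}
Multiplication by $\ch_j(\alpha)$ is an isomorphism $\R(e)\to\C/\R(e+j)$. Moreover $F^{e+j}H^m(T,\C)=0$ for $m<e+j$.

For $q=e=m=1$, the map $\partial$ is bijective because $j\geq2$. Define $\rho$ by composing $\ch_{j+1}$ with the inverse of $\pm\partial(\ch_j(\alpha)\cdot-)$. For $e=q+1$ we have $m=q+2<e+j$, so $\partial$ is injective. Both assertions follow from (\ref{res}) and (\ref{prod}), applied to $T=W_{\C}$ and $\beta'=\beta-\bar\beta$, by passing to the limit over the models $W$.
\end{proof}

\subsection{Criteria for non-vanishing}

Let $N(V)\subset H^2_{\mathrm B}(V,\R(1))$ be the real span of the classes of line bundles on $V_{\Qb}$. We have exact sequences of presheaves
\begin{gather}
0\to \cO(V_E)^\times\to\cO((\eta_V)_E)^\times\to\Div(V_E)\to\Pic(V_E)\to0,\label{s1}\\
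0\to H^1_{\mathrm B}(V,\R(1))\to H^1_{\mathrm B}(\eta_V,\R(1))\to\Div(V_{\Qb})\otimes\R\to N(V)\to0.\label{s2}
\end{gather}
The second one is a limit of Gysin sequences. The formulas
\begin{equation*}
\gamma(u)=\cl(u/\bar u),\qquad\gamma(D)=D-\bar D,\qquad\gamma(L)=c_1(L)-c_1(\bar L)
\end{equation*}
define a morphism $\gamma$ from (\ref{s1}) to (\ref{s2}). Let $\cU$ and $\cP$ be the sheaves associated with the first and last terms of (\ref{s1}), and let $\cH$ and $\cN$ be the corresponding sheaves for (\ref{s2}).

The two middle terms of each sequence are acyclic sheaves by Lemma \ref{acyc}. So we get a commutative diagram with exact rows
\begin{equation}\label{diag}
\begin{array}{ccccccccc}
0&\to&H^1(X,\cU)&\to&\Pic(X_E)&\to&H^0(X,\cP)&\xrightarrow{\delta}&H^2(X,\cU)\\
&&\downarrow\gamma&&\downarrow\gamma&&\downarrow\gamma&&\downarrow\gamma\\
0&\to&H^1(X,\cH)&\to&N(X)&\to&H^0(X,\cN)&\xrightarrow{\delta}&H^2(X,\cH),
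\end{array}
\end{equation}
where $\delta$ is the iterated connecting map. For $i\geq1$ the connecting maps are isomorphisms
\begin{equation}\label{delta}
\delta\colon H^i(X,\cP)\xrightarrow{\sim}H^{i+2}(X,\cU),\qquad\delta\colon H^i(X,\cN)\xrightarrow{\sim}H^{i+2}(X,\cH),
\end{equation}
and they commute with $\gamma$.

For a presheaf of spectra $F$ with homotopy sheaves $\pi_qF$, let
\begin{equation*}
d\colon H^i(X,\pi_qF)\to H^{i+2}(X,\pi_{q+1}F)
\end{equation*}
be the map given by the Postnikov invariant. It is the differential $d_2$ of the descent spectral sequence. It is natural in $F$ and commutes with suspension up to sign. Let $\widetilde K^E(V)$ be the fiber of the rank map $K(V_E)\to H^0(V_E,\Z)$, and put $\widetilde\cK^E_0=\pi_0\widetilde K^E$.

\begin{prop}\label{crit}
\begin{enumerate}
\item Let $L\in\Pic(X_E)$ have image zero in $H^0(X,\cP)$, and assume $\gamma(L)\neq0$ in $N(X)$. Then $\tau([L]-1)\in K_{2j-1}(R)$ has infinite order and has image zero in $H^0(X,\cK_{2j-1})$. Moreover $H^1(X,\cK_{2j})_{\Q}\neq0$.
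\item Let $\zeta\in H^i(X,\widetilde\cK^E_0)$, and assume $\delta\gamma\det(\zeta)\neq0$ in $H^{i+2}(X,\cH)$. Then $\tau\zeta\in H^i(X,\cK_{2j-1})$ and $d\tau\zeta\in H^{i+2}(X,\cK_{2j})$ have infinite order.
\end{enumerate}
\end{prop}

\begin{proof}
1. The class $[L]-1$ vanishes in $K_0(V_E)$ for some Nisnevich covering $V\to X$, so $\tau([L]-1)$ vanishes in $K_{2j-1}(V)$. It has infinite order by Lemma \ref{reg}.2. By (\ref{diag}), $L$ defines an element of $H^1(X,\cU)$ with nonzero image in the real vector space $H^1(X,\cH)$. By Lemma \ref{reg}.1, the map $\gamma\colon\cU\to\cH$ factors through $\cK_{2j}$. This gives the last assertion.

2. The determinant is a morphism from $K$ to the spectrum of the Picard groupoid of graded line bundles (\cite[\S12]{BS}). On the rank zero part it induces a morphism $\det\colon\widetilde K^E\to P$, where $P(V)$ is the spectrum of the Picard groupoid of line bundles on $V_E$. Through $D\mapsto\cO(D)$, this groupoid is presented by the two-term complex in the middle of (\ref{s1}). So $P$ is the Eilenberg--MacLane spectrum of that complex, and $d=\pm\delta$ for $P$. Lemma \ref{reg}.1 and the naturality of $d$ now give
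\begin{equation*}
\rho\, d\tau\zeta=\pm\rho\tau\, d\zeta=\pm\gamma\det(d\zeta)=\pm\gamma\delta\det(\zeta)=\pm\delta\gamma\det(\zeta).
\end{equation*}
This is a nonzero element of a real vector space.
\end{proof}

Two elementary facts will be used in both of the following sections.

\begin{lem}\label{pic0}
Let $T$ be a smooth quasi-projective variety over $\Qb$ and $T^c$ a smooth projective compactification. If $L\in\Pic(T)$ and $c_1(L)=0$ in $H^2(T(\C),\R(1))$, then a positive power of $L$ is in the image of the divisible group $\Pic^0(T^c)$.
\end{lem}

\begin{proof}
After taking a power, we may assume that the integral class of $L$ is zero. The kernel of $H^2(T^c(\C),\Z(1))\to H^2(T(\C),\Z(1))$ is generated by the classes of boundary divisors. Hence $L$ has an extension to $T^c$ with integral class zero, and this extension lies in $\Pic^0(T^c)$.
\end{proof}

\begin{lem}\label{princ}
Let $A$ be a semi-local ring. If $x,y,a_-,a_+\in A$ generate the unit ideal and $xy=a_-a_+$, then the ideal $(x,a_-)$ is principal.
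\end{lem}

\begin{proof}
At a maximal ideal, it is generated by $1$ if $x$ or $a_-$ is a unit, by $a_-$ if $y$ is a unit, and by $x$ if $a_+$ is a unit. A finitely generated locally cyclic module over a semi-local ring is cyclic.
\end{proof}

\section{Computations along a normal crossing variety}\label{nc}

Let $r\geq1$. Put $h=t_1\cdots t_r$ and $u=1+c(t_1+\cdots+t_r)$, and let $X$ be the spectrum of
\begin{equation*}
R_r=B[x,y,t_1,\dots,t_r]_{(p,x,y,t_1,\dots,t_r)}/(xy+uh^2-\varepsilon p).
\end{equation*}
The equation is congruent to $-\varepsilon p$ modulo the square of the maximal ideal. So $R_r$ is regular of dimension $r+2$. The closed subscheme
\begin{equation*}
S=\{x=y=h=0\}=\Spec\bigl(k[t_1,\dots,t_r]_{(t_1,\dots,t_r)}/(t_1\cdots t_r)\bigr)
\end{equation*}
is a localization of a normal crossing variety over $k$.

Let $f\colon X'\to X$ be the \'etale double covering defined by $\mu^2=u$, and $\iota$ its involution. Put $V'=V\times_XX'$. For a closed subscheme $Z\subset X$, define a sheaf on $X$ by
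\begin{equation*}
\cA_Z(V)=\{\varphi\colon V'\times_XZ\to\Z\ \text{locally constant}\mid\varphi\circ\iota=-\varphi\}.
\end{equation*}
Its stalk at a point $v\in V$ is zero if $v$ does not lie over $Z$. Otherwise the stalk is the group of anti-invariant functions on the fiber of $V'$ over $v$, because a finite algebra over a henselian local ring is a product of local rings.

\begin{lem}\label{coh}
We have $H^{r-1}(X,\cA_S)=\Z$ and $H^{r-1}(X,\cA_S\otimes\R)=\R$, and the natural map between them is the inclusion.
\end{lem}

\begin{proof}
For a nonempty subset $I\subset\{1,\dots,r\}$, let $S_I\subset S$ be defined by $t_a=0$ for $a\in I$. The description of the stalks shows that the Mayer--Vietoris complex
\begin{equation*}
0\to\cA_S\to\bigoplus_{|I|=1}\cA_{S_I}\to\bigoplus_{|I|=2}\cA_{S_I}\to\cdots\to\cA_{S_{\{1,\dots,r\}}}\to0
\end{equation*}
is exact. Since $S_I$ is regular, a locally constant function on an \'etale $S_I$-scheme is the same as a function on its generic points. So $\cA_{S_I}$ is acyclic by Lemma \ref{acyc}.

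If $|I|<r$, the restriction $1+c\sum_{a\notin I}t_a$ of $u$ is not a square in the function field of $S_I$. Then $X'\times_XS_I$ is connected and $\cA_{S_I}(X)=0$. If $|I|=r$, then $S_I$ is the closed point, where $u=1$, and $\cA_{S_I}(X)=\Z$. The same computation applies with real coefficients.
\end{proof}

On $X'_O$ we have
\begin{equation*}
xy=a_-a_+,\qquad a_\pm=s\pm\mu h .
\end{equation*}
Let $D_\pm\subset X'_E$ be defined by $x=a_\pm=0$. Since $a_-+a_+=2s$ is a unit on $X'_E$, these are disjoint effective Cartier divisors, and $D_-+D_+=\operatorname{div}(x)$. Both $\iota$ and conjugation exchange them.

\begin{lem}\label{sigma}
The morphism $\cA_X\to\widetilde\cK^E_0$, $\varphi\mapsto f_*(\varphi\cdot[\cO_{D_-}])$, factors through a morphism $\sigma\colon\cA_S\to\widetilde\cK^E_0$.
\end{lem}

\begin{proof}
The map $\cA_X\to\cA_S$ is bijective on the stalks over $S$, and the other stalks of $\cA_S$ are zero. So we must show that the given morphism is zero at a point $v\in V$ not lying over $S$.

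The ring $\cO^h_{V,v}[\mu]\otimes O$ is semi-local, and its maximal ideals lie over $v$. If one of them contained $x,y,a_-,a_+$, it would contain $h$, and $v$ would lie over $S$. So $(x,a_-)$ is principal in this ring by Lemma \ref{princ}. Thus $[\cO_{D_-}]=1-[\cO(-D_-)]$ vanishes on its generic fiber.
\end{proof}

\begin{lem}\label{deg}
There is a morphism $\deg\colon\cN\to\cA_S\otimes\R$ such that the composite
\begin{equation*}
\cA_S\xrightarrow{\sigma}\widetilde\cK^E_0\xrightarrow{\det}\cP\xrightarrow{\gamma}\cN\xrightarrow{\deg}\cA_S\otimes\R
\end{equation*}
is multiplication by $-4$.
\end{lem}

\begin{proof}
Let $F\subset\Qb$ be a finite extension of $E$. Put $\Lambda=\Omega\cap F$, and let $\kappa$ be the residue field of this discrete valuation ring. Let $Y\subset V'_\Lambda\times\mathbb P^1$ be defined by
\begin{equation*}
xT_1=a_-T_0,\qquad yT_0=a_+T_1 .
\end{equation*}
Since $a_-$ and $a_+$ have no common zero on $V'_F$, the projection $Y_F\to V'_F$ is an isomorphism. Put $\Gamma=\Lambda[c,t_1,\dots,t_r,\mu^{\pm1}]/(\mu^2-u)$, which is \'etale over $\Lambda[c,t_1,\dots,t_r]$. The two standard charts of $Y$ are localizations of schemes \'etale over
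\begin{equation*}
\Spec\Gamma[y,T_0]/(yT_0-a_+)\quad\text{and}\quad\Spec\Gamma[x,T_1]/(xT_1-a_-).
\end{equation*}
So $Y$ is a local complete intersection, flat over $\Lambda$.

In the first chart, the special fiber $Y_\kappa$ has the equation $yT_0=\mu t_1\cdots t_r$. It is smooth except where $y$, $T_0$ and at least two of the $t_a$ vanish, and this locus has codimension at least $3$ in $Y_\kappa$. The second chart is similar. Hence $Y_\kappa$ is normal and $Y$ is regular in codimension at most $3$. By Grothendieck's theorem (\cite[XI, Corollaire 3.14]{SGA2}), a local complete intersection which is factorial in codimension at most $3$ is factorial. Thus $Y$ is locally factorial.

Consequently every line bundle $L$ on $V'_F$ extends to $Y$. Two extensions differ by a combination of irreducible components of $Y_\kappa$. These components are disjoint and their sum is principal, so each of them defines a line bundle which is trivial on $Y_\kappa$. Hence the restriction to $Y_\kappa$ of an extension of $L$ depends only on $L$. Now $Y_\kappa$ contains $(V'\times_XS)_\kappa\times\mathbb P^1$. Taking degrees on these projective lines, we obtain a locally constant function $\deg'(L)$ on $(V'\times_XS)_\kappa$. The construction commutes with \'etale pull-back and with enlarging $F$. It therefore gives a natural homomorphism
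\begin{equation*}
\deg'\colon\Pic(V'_{\Qb})\to H^0\bigl((V'\times_XS)_{\overline{\F}_p},\Z\bigr).
\end{equation*}
The assignment $(T_0,T_1)\mapsto(x,a_-)$ identifies $\cO(1)|_{Y_F}$ with $\cO(-D_-)$. So $\deg'\cO(D_\pm)=\pm1$.

The target of $\deg'$ is torsion-free and has no nonzero divisible subgroup. By Lemma \ref{pic0}, the map $L\mapsto\deg'(f^*L)$ factors through the image of $\Pic(V_{\Qb})$ in $H^2_{\mathrm B}(V,\Q(1))$. Tensoring this image with $\R$ gives $N(V)$, so the map extends linearly to $N(V)$. Average the resulting functions over $\operatorname{Gal}(\overline{\F}_p/\F_p)$, which acts on them with finite orbits, and apply $(1-\iota^*)/2$. This defines $\deg\colon N(V)\to\cA_S(V)\otimes\R$, naturally in $V$.

Let $\varphi\in\cA_X(V)$. Then $\gamma\det\sigma(\varphi)$ is the class of the divisor $f_*(\varphi(D_--D_+))$. Its pull-back to $V'_E$ is $2\varphi(D_--D_+)$, on which $\deg'$ takes the value $-4\varphi$. Since $\cA_X\to\cA_S$ is surjective, the lemma follows.
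\end{proof}

\begin{thm}\label{A}
Let $r\geq1$ and $X=\Spec(R_r)$. There is a class $\xi\in H^{r-1}(X,\cK_{2j-1})$ such that $\xi$ and $d\xi\in H^{r+1}(X,\cK_{2j})$ have infinite order.
\end{thm}

\begin{proof}
Let $\zeta\in H^{r-1}(X,\widetilde\cK^E_0)$ be the image under $\sigma$ of a generator of $H^{r-1}(X,\cA_S)$. By Lemmas \ref{coh} and \ref{deg}, $\gamma\det(\zeta)\neq0$ in $H^{r-1}(X,\cN)$. In view of Proposition \ref{crit}.2, we can take $\xi=\tau\zeta$ once we know that $\delta$ is injective on $H^{r-1}(X,\cN)$.

For $r\geq2$ this is (\ref{delta}). For $r=1$ it is enough by (\ref{diag}) to show $N(X)=0$. The scheme $X_{\Qb}$ is a localization of the spectrum of
\begin{equation*}
\Qb[c,t_1,x,y]/(xy+ct_1^3+t_1^2-\varepsilon p).
\end{equation*}
In this domain $x$ is a prime element, because $ct_1^3+t_1^2-\varepsilon p$ is irreducible in $\Qb[c,t_1]$. Inverting $x$ gives the factorial ring $\Qb[c,t_1,x^{\pm1}]$. By Nagata's criterion the domain is factorial, so $\Pic(X_{\Qb})=0$.
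\end{proof}

\begin{rem}
The differential $d$ kills the image of $K_{2j-1}(R)$ in $H^0(X,\cK_{2j-1})$. So the case $r=1$ shows that $K_{2j-1}(R_1)_{\Q}\to H^0(X,\cK_{2j-1})_{\Q}$ is not surjective.
\end{rem}

\section{Classes which vanish on the henselization}\label{kernel}

\subsection{A locally trivial line bundle}

In this section we consider rings $R$ with elements $v,x,y,z$ such that $x\neq0$ and
\begin{equation}\label{eqn}
v^2\phi^2g=\varepsilon p,\qquad\text{where}\quad\phi=x-z^2,\quad g=z^2+xy .
\end{equation}
On $X_E$, the function $w=s/(v\phi)$ is a unit, and
\begin{equation*}
w^2=g,\qquad\bar w=-w,\qquad xy=(w-z)(w+z).
\end{equation*}
Let $J=(x,w-z)\subset\cO(X_E)$. Since $w-z$ and $w+z$ generate the unit ideal, we have $J\bar J=(x)$. So $J$ is invertible and $\gamma(J)=2c_1(J)$.

\begin{lem}\label{loc}
The image of $J$ in $H^0(X,\cP)$ is zero.
\end{lem}

\begin{proof}
Let $A$ be the henselization of a local ring of $X$. We show that $J$ becomes principal in $A\otimes E$. If one of $x,y,z$ is a unit of $A$, this follows from Lemma \ref{princ}, applied to the semi-local ring $A[w]\subset A\otimes E$ and $a_\pm=w\pm z$.

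Otherwise $y$ lies in the maximal ideal. By Hensel's lemma, $1+y=\lambda^2$ for some $\lambda\in A$ with residue $1$. Put $\nu=(1+\lambda)^{-2}\in A^\times$. Then $1-\nu y=2/(1+\lambda)$, and so
\begin{equation*}
x-\nu(w-z)^2-\nu(w+z)^2+\nu^2xy^2=x(1-\nu y)^2-4\nu z^2=4\nu\phi .
\end{equation*}
For the element $\psi=x-\nu(w-z)^2$ of $J\cdot(A\otimes E)$, this identity and $xy=(w-z)(w+z)$ give
\begin{align*}
\psi\cdot\bigl(x-\nu(w+z)^2\bigr)&=4\nu\phi\cdot x,\\
\psi\cdot\bigl((w-z)-\nu y(w+z)\bigr)&=4\nu\phi\cdot(w-z).
\end{align*}
Since $\phi$ divides $p$, it is a unit of $A\otimes E$. Hence $\psi$ generates $J\cdot(A\otimes E)$.
\end{proof}

\subsection{The case of a finite residue field}

\begin{thm}\label{B}
Let $v,x,y,z$ be variables, and let $X$ be the spectrum of the regular local ring of dimension $4$
\begin{equation*}
R=\Z[v,x,y,z]_{(p,v,x,y,z)}/\bigl(v^2(x-z^2)^2(z^2+xy)-\varepsilon p\bigr).
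\end{equation*}
For $n=2j-1$ and for $n=2j$, the kernel of $K_n(R)\to H^0(X,\cK_n)$ contains an element of infinite order.
\end{thm}

\begin{proof}
Put $\beta_0=[J]-1\in K_0(X_E)$ and $\beta_1=\beta_0\cdot\{w\}\in K_1(X_E)$. By Lemma \ref{loc}, $\tau(\beta_0)$ and $\tau(\beta_1)$ vanish on a Nisnevich covering of $X$. We have
\begin{equation*}
\ch_1^{\mathrm B}(\beta_0-\bar\beta_0)=2c_1(J),\qquad\ch_2^{\mathrm B}(\beta_1-\bar\beta_1)=\pm2c_1(J)\cup\cl(w).
\end{equation*}
By Lemma \ref{reg}.2, both elements have infinite order if $c_1(J)\cup\cl(w)\neq0$ in $H^3_{\mathrm B}(X,\R(2))$.

Assume that this class is zero. Let $W_0\subset\mathbb A^4_{\Z_{(p)}}$ be the hypersurface (\ref{eqn}). There is a polynomial $\chi\in\Z[v,x,y,z]$, with constant term prime to $p$, such that the integral class $c_1(J)\cup\cl(w)$ is torsion on the complex points of $W=W_0[1/\chi]$. Choose a prime $l\neq p$ which does not divide its order. The comparison of Betti and \'etale cohomology gives
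\begin{equation}\label{zero}
c_1(J)\cup\cl(w)=0\quad\text{in }H^3_{\text{\'et}}(W_{\Qb},\mu_l^{\otimes2}).
\end{equation}

We specialize this relation along a smooth $\Omega$-scheme. Put
\begin{equation*}
Q=\Spec\Omega[x,y,z,(x-z^2)^{-1}]/(z^2+xy-1),\qquad J_Q=(x,1-z),
\end{equation*}
and choose $\varpi\in\Omega$ with $\varpi^4=s$. If $\theta$ is the coordinate of $\mathbb G_m$, the formula
\begin{equation*}
(x,y,z,\theta)\longmapsto\Bigl(\frac{\varpi}{\theta^3(x-z^2)},\ \varpi^2\theta^2x,\ y,\ \varpi\theta z\Bigr)
\end{equation*}
defines a morphism $Q\times\mathbb G_m\to(W_0)_\Omega$. It is an isomorphism on generic fibers, under which $w=\varpi\theta$ and $J=J_Q$. Let $T$ be the inverse image of $W_\Omega$. It is smooth over $\Omega$, and its special fiber is $Q_0\times\mathbb G_m$, where $Q_0\subset Q_{\overline{\F}_p}$ is defined by $\chi(0,0,y,0)\neq0$.

The ring $\Omega$ is strictly henselian with algebraically closed fraction field. So the derived direct image of $\Z/l$ under $\Spec(\Qb)\to\Spec(\Omega)$ is $\Z/l$. By smooth base change (\cite[XVI]{SGA4}), the same holds for $T_{\Qb}\to T$, and these two schemes have the same \'etale cohomology modulo $l$. Hence (\ref{zero}) implies that $c_1(J_Q)\cup\cl(\theta)$ vanishes on $T$, and therefore on $Q_0\times\mathbb G_m$. By the K\"unneth formula and the Kummer sequence, $J_Q$ is divisible by $l$ in $\Pic(Q_0)$.

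On the other hand, the Picard group of the quadric $z^2+xy=1$ over $\overline{\F}_p$ is infinite cyclic and generated by $J_Q$. Indeed, the complement of the two lines $x=0$, $z=\pm1$ is $\mathbb G_m\times\mathbb A^1$. We obtain $Q_0$ from this quadric by removing the curve $x=z^2$ and finitely many curves $y=y_0$, where $y_0\neq0$ because $\chi$ has a unit constant term. The first curve is $\{z^2(1+y)=1\}\cong\mathbb G_m$, and the others are affine lines. They are all principal prime divisors. So $\Pic(Q_0)$ is also infinite cyclic and generated by $J_Q$, a contradiction.
\end{proof}

\subsection{The two-dimensional case}

Let $a,b$ be variables. We now take
\begin{equation*}
v=1,\qquad x=a+b^4,\qquad y=a^3+cb^3,\qquad z=b^2,
\end{equation*}
so that $\phi=a$ and $g=b^4+(a+b^4)(a^3+cb^3)$. Let $X$ be the spectrum of
\begin{equation}\label{R2}
R=B[a,b]_{(p,a,b)}/(a^2g-\varepsilon p).
\end{equation}
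This is a regular local ring of dimension $2$, with parameters $a,b$ and residue field $k$.

\begin{lem}\label{inf}
The class of $J$ has infinite order in $\Pic(X_E)$.
\end{lem}

\begin{proof}
The leading form of $g$ is $g_4=a^4+cab^3+b^4$. It is separable over $k$, since its discriminant is $256-27c^4$. Blow up the closed point of $X$. The divisor of $g$ becomes four times the exceptional line plus a regular curve transversal to that line. So the normalization $Y$ of the blow-up in the function field of $X_E$, which is generated by $w=\sqrt g$, is a regular double covering. We have $Y[1/p]=X_E$, and the inverse image of the exceptional line is the smooth projective curve $C\colon w^2=g_4$ over $k$.

A prime divisor of $Y$ contained in $\{p=0\}$ is either $C$, or lies over the strict transform of $\{g=0\}$ or of $\{a=0\}$. The covering is ramified over the former. It is inert over the latter, because $g|_{a=0}=b^4(1+cb^3)$ is not a square in $k(b)$. So all these prime divisors are stable under conjugation.

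The strict transform of $\{x=0\}$ meets the exceptional line transversally at $a=0$. Its inverse image is a disjoint union $D\sqcup\bar D$, where $J=\cO(-D)$ on $X_E$. The curves $D$ and $\bar D$ meet $C$ transversally at the two points $P$ and $\bar P$ with $a=0$.

Suppose that $J^m$ is generated by $\psi$ for some $m>0$. Then $\psi/\bar\psi$ has divisor $m(D-\bar D)$ on $Y$. Its restriction to $C$ has divisor $m(P-\bar P)$, so it is a nonconstant unit on $C\setminus\{P,\bar P\}$. This affine curve is the generic fiber of
\begin{equation*}
M=\Spec\F_p[c,b,w]/(w^2-b^4-cb^3-1)\longrightarrow\Spec\F_p[c].
\end{equation*}
The surface $M$ is smooth. The fibers are integral, since $b^4+c_0b^3+1$ is not a square in $\overline{\F}_p[b]$ for any $c_0\in\overline{\F}_p$. Hence a unit on the generic fiber is the product of an element of $k^\times$ and a unit on $M$. But $M[1/b]=\Spec\F_p[b^{\pm1},w]$ and $b$ is not a unit on $M$. So all units on $M$ are constant, a contradiction.
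\end{proof}

\begin{thm}\label{C}
Let $R$ be the ring (\ref{R2}). The kernel of $K_{2j-1}(R)\to H^0(X,\cK_{2j-1})$ contains an element of infinite order, and $H^1(X,\cK_{2j})_{\Q}\neq0$.
\end{thm}

\begin{proof}
By Lemma \ref{loc} and Proposition \ref{crit}.1, we have to show that $c_1(J)\neq0$ in $N(X)$. The fraction field of $R$ has transcendence degree $2$ over $\Q$. The equation $a^2g=\varepsilon p$ is linear in $c$, with coefficient $a^2b^3(a+b^4)\neq0$. So this field is the rational function field $\Q(a,b)$. For any model $W$ of $X$, a smooth projective compactification of the component of $W_{\Qb}$ containing $X_{\Qb}$ therefore has $\Pic^0=0$.

If $c_1(J)=0$, then Lemma \ref{pic0} shows that $J$ is torsion in $\Pic(X_F)$ for a finite extension $F$ of $E$. Taking the norm, we see that $J$ is torsion in $\Pic(X_E)$. This contradicts Lemma \ref{inf}.
\end{proof}

\subsection{Proof of the main theorems}\label{end}

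Write $n\geq3$ as $2j-1$ or $2j$ with $j\geq2$.

For Theorem \ref{higher}, apply Theorem \ref{A} with $r=i+1$ if $n$ is odd, and with $r=i-1$ if $n$ is even and $i\geq2$. If $n$ is even and $i=1$, apply Theorem \ref{C}.

Theorem \ref{hens} follows from Theorems \ref{B} and \ref{C}, since the stalk of the Nisnevich sheaf $\cK_n$ at the closed point is $K_n(R^h)$ and the completion of $R$ is an $R^h$-algebra.

These two theorems and Proposition \ref{small} give Theorem \ref{main}.\qed

\begin{rem}
Both sides of (\ref{comp}) commute with the passage from the affine open neighborhoods of a point to its local ring. Hence, for every $n\geq3$ and $i\geq0$, the rational comparison also fails on a regular affine scheme of finite type over $\Z$.
\end{rem}

\subsection{Questions}

Our method uses real regulators and singular special fibers, and we have carried it out only for odd $p$. It says nothing about the following cases.

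\begin{qu}
Is (\ref{comp}) bijective for $n=2$ without tensoring with $\Q$?
\end{qu}

\begin{qu}
Is (\ref{comp}) bijective for all $n$ when $\dim X=1$?
\end{qu}

A negative answer to the second question would disprove Gersten's conjecture for discrete valuation rings. So the dimension in Theorem \ref{C} is the least possible unless that conjecture fails.

\end{document}
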